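\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\PS}{\mathrm{PSPACE}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\SPEC}{\mathrm{SPEC}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}

\title{\textbf{The complexity of certified spectral computation for
quasiperiodic Schr\"odinger operators}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Finite sections compute the spectrum of a quasiperiodic Schr\"odinger operator
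with error control, at a cost exponential in the number of digits. We determine
the complexity of this task for two or more frequencies: it is $\PS$-complete.

Hardness holds already for scalar operators on $\ell^2(\Z)$ whose potential is a
trigonometric polynomial on the two-torus, with all coefficients listed in the
input and with exponentially small analytic norm. It extends to the Lyapunov
exponent and the integrated density of states. Unless $\NP=\PS$, the spectral
gaps of these operators have no certificates of polynomial size.

For one frequency, the same construction shows that it is $\NP$-hard to decide
whether a given pixel meets the Hofstadter butterfly of a given trigonometric
potential.
\end{abstract}

\noindent\textbf{MSC 2020:} 47B36, 68Q17 (primary); 47A10, 65Y20, 37C55
(secondary).

\section{Introduction and overview}\label{sec:intro}

\paragraph{Spectra at high precision.}
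Let $\T=\R/\Z$. For a real trigonometric polynomial $v$ on $\T^d$, a frequency
vector $\alpha\in\R^d$ and a phase $\theta\in\T^d$, consider
\[
(H_{v,\alpha,\theta}\psi)_j=\psi_{j+1}+\psi_{j-1}+v(\theta+j\alpha)\psi_j
\quad\text{on }\ell^2(\Z),
\qquad
\Sigma(v,\alpha):=\bigcup_{\theta\in\T^d}\sigma(H_{v,\alpha,\theta}).
\]
If $1,\alpha_1,\dots,\alpha_d$ are rationally independent, every phase has the
same spectrum. These sets can have structure on all scales, and computation has
guided their study since Hofstadter's butterfly~\cite{Hof}.

Finite sections and periodic approximants give rigorous
algorithms~\cite{Arv,PEF,CRH,CCL,HMT,CEF}. At resolution $2^{-n}$ they use
matrices of size exponential in $n$, although the operator is described by a
short list of numbers. It is natural to ask whether this cost can be avoided.
For one frequency, renormalization along the continued fraction of $\alpha$
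reaches exponentially long scales in linearly many steps~\cite{HS,AK}. One might
hope that a multidimensional continued fraction, together with analyticity,
gives an efficient method for several frequencies. We show that, unless
$\mathrm P=\PS$, no efficient method of any kind exists.

\paragraph{The spectral problem with $d$ frequencies.}
Rational numbers are written in binary. A trigonometric polynomial is given by
the list of \emph{all} its Fourier coefficients $\hat v(k)\in\Q+i\Q$ with
$|k|_\infty\le\deg v$. Its degree is therefore bounded by the input length, and
no computation can be hidden in a high harmonic.

\begin{definition}
An instance of $\SPEC_d$ consists of $v$, $\alpha\in\Q^d$, $E\in\Q$ and a
rational $\varepsilon>0$. The task is to accept if
$\dist(E,\Sigma(v,\alpha))\le\varepsilon$ and to reject if
$\dist(E,\Sigma(v,\alpha))\ge2\varepsilon$. Either answer is allowed in between.
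\end{definition}

\begin{theorem}\label{thm:main}
For each $d\ge2$, $\SPEC_d$ is $\PS$-complete under polynomial-time many-one
reductions. More precisely, from a quantified Boolean formula $\Psi$ of length
$n$ one can compute in polynomial time a real trigonometric polynomial $v$ on
$\T^2$, a vector $\alpha\in\Q^2$ and a rational $\varepsilon>0$ such that:
\begin{enumerate}
\item if $\Psi$ is true, then
$[-2\varepsilon,2\varepsilon]\subset\sigma(H_{v,\alpha,\theta})$ for every
$\theta$;
\item if $\Psi$ is false, then
$[-2\varepsilon,2\varepsilon]\cap\sigma(H_{v,\alpha,\theta})=\emptyset$ for every
$\theta$;
\item $|v(x,y)|\le2^{-n}$ whenever
$|\operatorname{Im}x|,|\operatorname{Im}y|\le n$.
\end{enumerate}
\end{theorem}

\paragraph{Gaps without short certificates.}
Every spectral gap can be certified by a finite computation
(Lemma~\ref{lem:local}). Theorem~\ref{thm:main} limits how far such a
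certificate can be compressed. Unless $\NP=\PS$, neither the presence nor the
absence of spectrum near $E$ has proofs checkable in time polynomial in the
input length. The difficulty is not caused by the rationality of $\alpha$, and
it affects the other basic spectral quantities.

\begin{corollary}\label{cor:main}
\textup{(a)} The reduction also yields a rational $\varepsilon'>0$ such that,
for every $\alpha'\in\R^2$ with $|\alpha'-\alpha|\le\varepsilon'$, the number
$\dist(0,\Sigma(v,\alpha'))$ is at most $\varepsilon/2$ if $\Psi$ is true and at
least $3\varepsilon/2$ if $\Psi$ is false.

\textup{(b)} For $d\ge2$ it is $\PS$-hard to approximate the phase-averaged
Lyapunov exponent, or the integrated density of states, at a given energy to an
additive error given in binary.
\end{corollary}

\paragraph{Butterflies of one-frequency operators.}
For $v$ on $\T$, let
$\mathfrak B(v):=\{(\alpha,E)\in\R^2:E\in\Sigma(v,\alpha)\}$. Hofstadter's
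picture is $\mathfrak B(2\cos2\pi x)$. We measure distances in this plane in the
maximum norm.

\begin{theorem}\label{thm:pixel}
Given a real trigonometric polynomial $v$ on $\T$, a point $z\in\Q^2$ and a
rational $\varepsilon>0$, it is $\NP$-hard to distinguish
$\dist(z,\mathfrak B(v))\le\varepsilon$ from
$\dist(z,\mathfrak B(v))\ge2\varepsilon$.
\end{theorem}

\paragraph{The general mechanism.}
The two frequencies act as two nested loops. During one pass of the first
coordinate $x$, a weak potential acts on exponentially many sites. It can then
produce rotations whose angles are exponentially large multiples of the second
coordinate $y$. A short product of these rotations and of constant matrices reads
the digits of $y$ and evaluates a small formula in them. As $y$ goes round the
circle, the results spell an exponentially long word in $SL_2(\R)$, whose trace
is near $0$ if $\Psi$ is true and near $4$ otherwise. Both loops use the same
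$2\times2$ identity (Lemma~\ref{lem:square}). Since the spectrum involves all
phases, we must also handle the points where a digit of $y$ changes. We spread
each letter over several passes, with weights that are negligible at those
points and sum to one for every phase.

\paragraph{Related approaches.}
The closest work is that of Colbrook, Embree and Fillman~\cite{CEF}. They
classify spectral problems for aperiodic operators by the number of limits
required, with lower bounds from limit-periodic potentials. Puelz, Embree and
Fillman~\cite{PEF} treat a periodic approximant in time quadratic in its period.
Neither paper gives lower bounds in terms of the number of digits, and we know of
no earlier ones for this class. Known hardness results use richer inputs:
many-body Hamiltonians~\cite{CPW}, succinctly described sparse
matrices~\cite{FL}, or Lipschitz vector fields with exponentially fine
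structure~\cite{Kaw}.

Several of our tools come from complexity theory. Evaluation of formulas by
products in a fixed group is due to Barrington~\cite{Bar} and Ben-Or and
Cleve~\cite{BC}. Its use for $\PS$ is due to Cai and Furst~\cite{CF}. Bringmann,
Ikenmeyer and Zuiddam~\cite{BIZ} showed that $2\times2$ matrices suffice for
approximate evaluation, and Lemma~\ref{lem:square} is a variant of their squaring
construction. Encoding assignments by residues and roots of unity goes back
to~\cite{SM,Pla}. Realizing a perturbation of a cocycle by changing the potential
at consecutive sites is a familiar device, see for example~\cite{ABD}.

\paragraph{Organization.}
Section~\ref{sec:general}: the upper bound and a perturbation estimate.
Section~\ref{sec:words}: arithmetic in $SL_2(\R)$.
Section~\ref{sec:cocycle}: a cocycle that evaluates $\Psi$.
Section~\ref{sec:schr}: proofs of Theorem~\ref{thm:main} and
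Corollary~\ref{cor:main}.
Section~\ref{sec:pixel}: proof of Theorem~\ref{thm:pixel}.
Section~\ref{sec:disc}: scope of the results.

Throughout, $\|\cdot\|$ is the Euclidean or operator norm, and constants in
$O(\cdot)$ are absolute. In the reductions, $\poly$ stands for a fixed polynomial
in the formula length $n$, which may change from line to line.

\section{Finite sections and long products: general estimates}\label{sec:general}

\subsection{Certification in polynomial space}

The first lemma is a standard localization argument; compare~\cite{AMS,CCL,HMT}.

\begin{lemma}\label{lem:local}
For $N\ge2$, let $\mu_N$ be the infimum of $\|(H_{v,\alpha,\theta}-E)\psi\|$ over
all $\theta$ and all unit vectors $\psi$ supported in $\{1,\dots,N\}$. Then
\[
\mu_N-2N^{-1/2}\le\dist(E,\Sigma(v,\alpha))\le\mu_N .
\]
Consequently,
\begin{equation}\label{eq:freq}
|\dist(E,\Sigma(v,\alpha))-\dist(E,\Sigma(v,\alpha'))|
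\le2N^{-1/2}+N\Lip(v)\,|\alpha-\alpha'| .
\end{equation}
\end{lemma}

\begin{proof}
The distance is the infimum of $\|(H-E)\phi\|$ over all $H=H_{v,\alpha,\theta}$
and all unit vectors $\phi$. This gives the upper bound. As $I$ runs over all
intervals of $N$ integers, $\sum_I\|1_I\phi\|^2=N$ and
$\sum_I\|[H,1_I]\phi\|^2=4$. Translating $I$ only changes the phase, so
Minkowski's inequality gives
\[
\sqrt N\,\mu_N\le\Bigl(\sum_I\|(H-E)1_I\phi\|^2\Bigr)^{1/2}
\le\sqrt N\,\|(H-E)\phi\|+2 .
\]
Finally, replacing $\alpha$ by $\alpha'$ changes $\mu_N$ by at most
$N\Lip(v)|\alpha-\alpha'|$.
\end{proof}

\begin{proposition}\label{prop:upper}
For each $d$, $\SPEC_d$ can be solved in polynomial space.
\end{proposition}

\begin{proof}
Choose $N$ with $2N^{-1/2}\le\varepsilon/4$. Run through a rational grid of
phases whose mesh, multiplied by $\Lip(v)$, is at most $\varepsilon/16$. For each
grid phase let $G$ be the $(N+2)\times N$ matrix of $H-E$ on vectors supported in
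$\{1,\dots,N\}$, with the potential rounded to dyadic numbers within
$\varepsilon/16$. The least singular value of $G$, minimized over the grid, is
within $\varepsilon/8$ of $\mu_N$. By Lemma~\ref{lem:local}, it is correct to
reject exactly when all the matrices $G^TG-(3\varepsilon/2)^2I$ are positive
definite.

This is a test on the signs of leading principal minors. Integer determinants
are computable in space polylogarithmic in the length of the
matrix~\cite{Ber,Bor}. Our matrices have exponential size, and their entries,
with a common denominator cleared, can be recomputed on demand in polynomial
time. Hence polynomial space suffices.
\end{proof}

\subsection{Perturbation of long products}

A \emph{segment} of a sequence of matrices $A_0,A_1,\dots$ is a product
$A_j\cdots A_{i+1}A_i$ of consecutive terms. The empty product is included.

\begin{lemma}\label{lem:product}
Suppose that the segments of a finite sequence $(A_j)$ have norm at most $K$, and
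that $\sum_j\|A'_j-A_j\|\le\sigma\le1/K$. Then every segment of $(A'_j)$ is
within $2K^2\sigma$ of the corresponding segment of $(A_j)$.
\end{lemma}

\begin{proof}
Expand in the differences $A'_j-A_j$. A term with $r$ differences contains $r+1$
segments of $(A_j)$. The error is thus at most
$K(e^{K\sigma}-1)\le2K^2\sigma$.
\end{proof}

\section{Arithmetic by words in $SL_2(\R)$}\label{sec:words}

Put
\[
e_+=\begin{pmatrix}0&1\\0&0\end{pmatrix},\quad
e_-=\begin{pmatrix}0&0\\1&0\end{pmatrix},\quad
J=e_--e_+,\quad
u_\pm(t)=I+te_\pm,\quad R(t)=\exp(tJ).
\]
Then $J=R(\pi/2)$ and $Ju_\pm(t)J^{-1}=u_\mp(-t)$. Inversion in $SL_2(\R)$ is the
restriction of the adjugate, a linear isometry of $2\times2$ matrices. It
therefore preserves norms and distances.

A \emph{letter} is a matrix $\exp(tX)$ with $X\in\{e_+,e_-,J\}$, and $t$ is its
\emph{parameter}. The letters $u_\pm(t)$ are \emph{elementary}. A \emph{word} is
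a finite sequence of letters, multiplied with the first letter on the right. Its
inverse is obtained by reversing the order and negating the parameters.

Fix a rational $0<\delta<1$ and let $D=\operatorname{diag}(\delta^{-1},\delta)$.
Since
\[
u_+(t)u_-(-1/t)u_+(t)=\begin{pmatrix}0&t\\-1/t&0\end{pmatrix},
\]
the product of the cases $t=1/\delta$ and $t=-1$ expresses $D$ as a word of six
elementary letters.

\begin{lemma}\label{lem:square}
For $W\in SL_2(\R)$ and $|c|\le1$ define
$S_c(W):=DW\,u_-(-c\delta^2)\,W^{-1}D^{-1}$. Then
\[
\|S_c(W)-u_+(cW_{12}^2)\|\le2\delta^2\|W\|^2 .
\]
\end{lemma}

\begin{proof}
Write $a=W_{12}$ and $b=W_{22}$. Then
\[
We_-W^{-1}=\begin{pmatrix}ab&-a^2\\b^2&-ab\end{pmatrix},
\qquad
S_c(W)=\begin{pmatrix}1-c\delta^2ab&ca^2\\-c\delta^4b^2&1+c\delta^2ab\end{pmatrix}.
\qedhere
\]
\end{proof}

An \emph{arithmetic formula} is a binary tree with gates $+,-,\times$ whose
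leaves are real numbers, written either as $t$ or as $\sin^2t$. We assign a word
to each formula recursively. A leaf $t$ receives $u_+(t)$, and a leaf $\sin^2t$
receives $S_1(R(t))$. If two subformulas have words $W$ and $W'$, their sum,
difference and product receive
\begin{equation}\label{eq:gates}
WW',\qquad WW'^{-1},\qquad S_{1/4}(WW')\,S_{-1/4}(WW'^{-1}).
\end{equation}

\begin{lemma}\label{lem:formula}
There is an absolute constant $C$ with the following property. Let a formula have
depth $h$ and value $F$, and let all its subformulas have values in $[-V,V]$,
where $V\ge2$. If $V^{C(h+1)}\delta^2\le1$, then its word $W$ has length at most
$C^{h+1}$ and
\[
\|W-u_+(F)\|\le V^{C(h+1)}\delta^2 .
\]
\end{lemma}

\begin{proof}
The length bound is immediate from~\eqref{eq:gates}. At a leaf the error is at
most $2\delta^2$. Suppose that $W,W'$ are within $\zeta$ of $u_+(a),u_+(a')$,
where $|a|,|a'|\le V$ and $\delta^2\le\zeta\le1$. Both have norm at most $2V$. So
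$WW'^{\pm1}$ has norm at most $4V^2$ and is within $4V\zeta$ of $u_+(a\pm a')$.
By Lemma~\ref{lem:square},
\[
S_{\pm1/4}(WW'^{\pm1})=u_+\bigl(\pm\tfrac14(a\pm a')^2\bigr)+O(V^4\zeta).
\]
The product of these two matrices is $u_+(aa')+O(V^8\zeta)$. Each level thus
multiplies the error bound by at most $V^C$.
\end{proof}

\begin{remark}
The factor lost at each level does not depend on $\delta$, because $W$ and its
exact inverse both occur in $S_c(W)$. One value of $\delta$, with polynomially
many bits, therefore serves a formula of polynomial depth and exponential size.
\end{remark}

\section{A cocycle on the circle that evaluates quantified formulas}\label{sec:cocycle}

Deciding formulas $\Psi=\exists z_1\forall z_2\cdots\forall z_h\,\mathcal C(z)$,
with $h$ even and $\mathcal C$ in 3-CNF, is $\PS$-complete~\cite{SM}. Any
quantified formula can be brought to this form in polynomial time, without
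shortening it, so we assume this form. Write $[\Psi]\in\{0,1\}$ for the truth
value.

\subsection{An exponentially long word}

Let $P$ be the product of the first $\nu$ primes, where $\nu=O(n)$. A
\emph{residue formula} is a Boolean formula in an integer $k$, of depth
$O(\log n)$, with gates $\neg$ and binary $\wedge$. Its variables are the
statements $k\equiv a\pmod p$, for primes $p\mid P$ and $0\le a<p$.

We use three standard facts~\cite{Vol}. Sums of polynomially many binary
integers, and comparisons, have bounded fan-in circuits of logarithmic depth. The
same holds for the successive states of a fixed finite automaton. Such circuits
can be constructed and unfolded into formulas in polynomial time.

\begin{lemma}\label{lem:crt}
Residue formulas for the binary digits of $k\bmod P$ can be constructed in
polynomial time.
\end{lemma}

\begin{proof}
Tabulate the integers $t_p(a)\in[0,P)$ congruent to $a$ modulo $p$ and to $0$
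modulo $P/p$. Each digit of $t_p(k\bmod p)$ is a disjunction of variables. Add
these $\nu$ numbers. Compare the sum in parallel with
$0,P,\dots,(\nu-1)P$, and subtract the largest of these not exceeding it.
\end{proof}

\begin{proposition}\label{prop:long}
For a suitable $\nu=O(n)$ there is a $P$-periodic sequence $(g_k)$ of elementary
letters such that:
\begin{enumerate}
\item $g_k=I$ for $P/8\le k<P$;
\item the segments of $g_0,\dots,g_{P-1}$ have norm at most $2^{\poly}$;
\item $|\tr(g_{P-1}\cdots g_0)-4(1-[\Psi])|\le1/4$;
\item the letters $g_k\ne I$ belong to a set $\mathcal A$ of $O(n)$ letters with
rational parameters, and one can compute in polynomial time $\mathcal A$ and, for
each $g\in\mathcal A$, a residue formula $\Gamma_g$ for the statement $g_k=g$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the complete binary tree of depth $h$ with leaves $\mathcal C(z)$ and
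with $1-aa'$ at each node. Two levels compute a disjunction of conjunctions, so
the root has value $[\Psi]$. Apply Lemma~\ref{lem:formula} with $V=2$ and
$\delta=2^{-O(n)}$. The word of every node is then within $1/100$ of $u_+(0)$ or
$u_+(1)$, according to the value of the node.

The word of a node is obtained from the words $W_0,W_1$ of its children by a
fixed pattern. Each slot of the pattern holds $W_0^{\pm1}$, $W_1^{\pm1}$ or an
elementary letter. Add identity letters so that the number $B$ of slots is a power
of two. At a node of height $i$, split each slot holding a letter $u_\pm(t)$ into
$B^{i-1}$ copies of $u_\pm(t/B^{i-1})$. No product changes, and a node of height
$i$ now has a word of length exactly $B^i$.

Let $W$ be the word of the root. List its letters as $g_0,\dots,g_{B^h-1}$,
append $u_+(-1/2)$ and $u_-(-4)$, and fill the period with identities. Choose
$\nu$ so that $P\ge8(B^h+2)$. This gives (1). Property (3) follows from
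$\|W-u_+([\Psi])\|\le1/100$ and
\begin{equation}\label{eq:trace}
\tr\bigl(u_-(-4)\,u_+(-\tfrac12)\,u_+(t)\bigr)=4(1-t).
\end{equation}

An initial segment of $W$ consists of at most $B$ complete slots from each level
and at most one fractional power of a letter. Each of these factors has norm
$O(1/\delta)$. Initial segments therefore have norm at most $2^{\poly}$. Any
segment is a quotient of two initial ones, which proves (2).

For (4), let $0\le k<B^h$ and read its base-$B$ digits, most significant first.
Keep a sign, initially $+$, that records whether the current word is inverted. A
digit $j$ selects slot $j$ if the sign is $+$, and slot $B-1-j$ otherwise. If the
slot holds $W_z^{\pm1}$, record $z$ and multiply the sign by $\pm1$. If it holds
a letter, stop: the slot, the level and the sign determine $g_k$. If the reading
never stops, then $g_k=u_+(\pm\mathcal C(z_1,\dots,z_h))$ with the final sign.
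This is an automaton with three states, followed by the evaluation of a 3-CNF.
The cases $B^h\le k<P$ need only comparisons. Lemma~\ref{lem:crt} completes the
proof.
\end{proof}

\subsection{Reading the index from a real variable}

\begin{lemma}\label{lem:read}
Let $\Gamma$ be a residue formula and $m\le\poly$. One can construct in
polynomial time an arithmetic formula $\widetilde\Gamma(s)$ of depth $O(\log n)$,
whose leaves are rational constants and functions $\sin^2(\pi(s-a)/p)$, such that
$0\le\widetilde\Gamma\le1$ on $\R$ and
\[
|\widetilde\Gamma(s)-\Gamma(k)|\le2^{-m}
\qquad\text{whenever }k\in\Z,\ |s-k|\le\tfrac14 .
\]
\end{lemma}

\begin{proof}
Let $|s-k|\le1/4$ and $c=\sin^2(\pi(s-a)/p)$. If $k\equiv a\pmod p$ then
$c\le\sin^2\frac{\pi}{4p}$. Otherwise $c\ge\sin^2\frac{3\pi}{4p}$. The two bounds
differ by $\sin\frac\pi p\sin\frac\pi{2p}\ge2/p^2$. Choose a rational $c_p$
between them, at distance at least $1/(2p^2)$ from both. The polynomial
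\[
\sum_{0\le j\le c_pr}\binom rj c^j(1-c)^{r-j}
\]
maps $[0,1]$ to $[0,1]$. By Hoeffding's inequality it is within
$\exp(-r/(2p^4))$ of the truth value of $k\equiv a\pmod p$. Written with balanced
sums and products, it has depth $O(\log r)$.

Substitute these polynomials for the variables of $\Gamma$, and replace $\neg t$
by $1-t$ and $\wedge$ by multiplication. These operations preserve $[0,1]$, and
each level at most doubles the error. Hence some $r\le\poly$ suffices.
\end{proof}

Call a pair of real functions $Y,\omega$ on $\T=[-\frac12,\frac12)$
\emph{admissible} if $|Y|\le1$, $0\le\omega\le1$, and
\[
Y(y)=y\ \ (|y|\le\tfrac38),\qquad
\omega(y)=1\ \ (|y|\le\tfrac14),\qquad
\omega(y)=0\ \ (|y|\ge\tfrac38).
\]
A \emph{program} is a word whose parameters have the form $a+bY(y)+c\,\omega(y)$
with $a,b,c\in\Q+\pi\Q$.

\begin{proposition}\label{prop:program}
From $\Psi$ one can compute in polynomial time a program $M(y)$ and integers
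$2\le Q,K_1\le2^{\poly}$ such that the following holds for all admissible
$Y,\omega$. Every coset of $Q^{-1}\Z$ in $\T$ contains a point $\eta$ for which
the sequence $M(\eta+j/Q)$, $0\le j<Q$, has segments of norm at most $K_1$, and
\[
\bigl|\tr\bigl(M(\eta+\tfrac{Q-1}Q)\cdots M(\eta)\bigr)-4(1-[\Psi])\bigr|
\le\tfrac12 .
\]
\end{proposition}

\begin{proof}
\emph{An exact model.} For an integer $m$ chosen below, put $L=2m+1$, $Q=PL$ and
\[
\kappa(s)=\frac{4^m}{L\binom{2m}m}\cos^{2m}(\pi s).
\]
Then $0\le\kappa\le1$, and $\kappa(s)\le2^{-m}$ if $\dist(s,\Z)\ge1/4$. Since
$\kappa$ is a trigonometric polynomial of degree $m<L$ and mean $1/L$,
\begin{equation}\label{eq:unity}
\sum_{j=0}^{L-1}\kappa(s+j/L)=1\qquad\text{for every }s\in\R .
\end{equation}
Write $g_k=u_-(t_k^-)u_+(t_k^+)$ with $t_k^+t_k^-=0$. With $s=Py$ and
$k=\lfloor s+\frac12\rfloor$, define
\[
M^\circ(y)=u_-\bigl(t_k^-\kappa(s)\bigr)\,u_+\bigl(t_k^+\kappa(s)\bigr).
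\]
Choose $\eta$ in the given coset with $P\eta\in[-\frac12,-\frac12+\frac1L)$. The
points $\eta+j/Q$ pass through $k=0,\dots,P-1$ in order, with $L$ points for each
$k$. By~\eqref{eq:unity}, the $L$ matrices with index $k$ multiply to $g_k$. The
full product is therefore $g_{P-1}\cdots g_0$. All segments are bounded by some
$K_0\le2^{\poly}$ independent of $m$.

\emph{Approximation by a program.} Define
\[
F_\pm(y)=\omega(y)\,\kappa(PY(y))
\sum_{g=u_\pm(t)\in\mathcal A}t\,\widetilde\Gamma_g(PY(y)),
\]
and let $t_*\le2^{\poly}$ be the sum of the absolute values of the parameters in
$\mathcal A$. We claim that
\[
|F_\pm(y)-t_k^\pm\kappa(s)|\le2t_*2^{-m}\qquad\text{for all }y .
\]
By Proposition~\ref{prop:long}(1), $\omega(y)t_k^\pm=t_k^\pm$. In particular both
terms vanish if $|y|\ge3/8$. For other $y$ we have $PY(y)=s$. The claim then
follows from Lemma~\ref{lem:read} if $|s-k|\le1/4$, and from
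$\kappa(s)\le2^{-m}$ otherwise.

The $F_\pm$ are arithmetic formulas of depth $O(\log n)$. Their leaves are
rational constants, $\omega$, and squared sines of affine functions of $Y$. They
have polynomial size and constants of polynomial length, so all subformulas are
bounded by $2^{\poly}$. Lemma~\ref{lem:formula}, with a new value of $\delta$,
gives programs $W_\pm$ of polynomial length within $2^{-m}$ of $u_+(F_\pm)$. Set
$M=JW_-^{-1}J^{-1}W_+$. Then
\[
\|M(y)-M^\circ(y)\|=O\bigl((1+t_*)^22^{-m}\bigr).
\]
The numbers $K_0,t_*,P$ do not depend on $m$, and $Q=P(2m+1)$. For a large enough
$m\le\poly$, Lemma~\ref{lem:product} shows that corresponding segments differ by
at most $1/8$. Take $K_1=K_0+1$ and use Proposition~\ref{prop:long}(3).
\end{proof}

\section{Realization by two-frequency Schr\"odinger operators}\label{sec:schr}

For a solution of $H\psi=E\psi$ with potential $(v_j)$, the vector
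$(\psi_j,\psi_{j-1})^T$ is advanced by $A(v_j-E)$, where
\begin{equation}\label{eq:pair}
A(t)=\begin{pmatrix}-t&-1\\1&0\end{pmatrix}=Ju_-(t),
\qquad
A(t')A(t)=-u_+(-t')\,u_-(t).
\end{equation}
If the potential is periodic, then $E\in\sigma(H)$ exactly when the product of
these matrices over a period has trace in $[-2,2]$; see~\cite[Ch.~7]{Tes}.

\subsection{Blocks and averaging}\label{sub:blocks}

Let $T\ge12$ be real, and consider an orbit of the rotation of $\T$ by
$\frac12+\frac1{2T}$. Call a site a \emph{start} if its orbit point lies in
$[0,1/T)$. Two steps rotate by $1/T$, so starts occur infinitely often in both
directions. Number the sites from a start with orbit point $x_0$, and put
$x_j=x_0+j/(2T)$. Site $j$ has orbit point $x_j$ for even $j$ and $x_j+\frac12$
for odd $j$. The next start is therefore the least odd $q$ with
$x_q\ge\frac12$. We call the sites $0,\dots,q-1$ a \emph{block}. Always
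$|q-T|<2$, and $q=T$ if $T$ is an odd integer.

\begin{lemma}\label{lem:average}
There is an absolute constant $c>0$ with the following property. Let
$f_\pm:\R\to\R$ be supported in $[\frac18,\frac38]$, with supremum norms and
Lipschitz constants at most $\Lambda$, where $\Lambda\ge1$. Suppose that the
propagator $\Phi(x,x')$ of $z'=(f_+e_++f_-e_-)z$ has norm at most $K$ for all
$x\ge x'$. Let numbers $a_0,\dots,a_{q-1}$ on a block satisfy
\[
|Ta_j-f_-(x_j)|\le\tau\quad(j\text{ even}),\qquad
|Ta_j+f_+(x_j)|\le\tau\quad(j\text{ odd}).
\]
If $\sigma:=\tau+\Lambda^2/T\le c/K$, then
\[
A(a_{q-1})\cdots A(a_0)=\pm J\,\Phi(\tfrac12,0)+O(K^2\sigma).
\]
\end{lemma}

\begin{proof}
Let $j<q-1$ be even. By~\eqref{eq:pair} and the integral equation for $\Phi$,
both $-A(a_{j+1})A(a_j)$ and $\Phi(x_{j+2},x_j)$ equal
\[
I+T^{-1}\bigl(f_+(x_j)e_++f_-(x_j)e_-\bigr)+O(\sigma/T).
\]
There are fewer than $T$ such pairs, and
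$[x_0,x_{q-1}]\supset[\frac18,\frac38]$. By Lemma~\ref{lem:product}, the first
$q-1$ factors multiply to $\pm\Phi(\frac12,0)+O(K^2\sigma)$. Since
$f_-(x_{q-1})=0$, the last factor is $J+O(\tau/T)$.
\end{proof}

\subsection{From a program to a trigonometric polynomial}\label{sub:potential}

Given a program $M$, append the letter $R(-\pi/2)$. Write the resulting letters
as $\exp(\varphi_i(y)X_i)$, $1\le i\le\ell$, so that their product is
$J^{-1}M(y)$. Put $\rho=1/(4\ell)\le1/8$. For an integer $r\ge2$, let $\chi$ be
the $r$-fold convolution of the uniform probability density on
$[-\frac\rho{2r},\frac\rho{2r}]$. It is even and supported in
$[-\frac\rho2,\frac\rho2]$. Moreover $\chi\le r/\rho$,
$\Lip(\chi)\le(r/\rho)^2$, and
\begin{equation}\label{eq:spline}
\hat\chi(\xi)=\Bigl(\frac{\sin(\pi\rho\xi/r)}{\pi\rho\xi/r}\Bigr)^r .
\end{equation}
Let $Y$ and $\omega$ be the convolutions of $\chi$ with the periodic extensions
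of $y$ and of $1_{[-5/16,5/16]}(y)$ from $[-\frac12,\frac12)$. This pair is
admissible. With $c_i=\frac18+(i-\frac12)\rho$, define $f_\pm$ by
\begin{equation}\label{eq:field}
f_+(x,y)e_++f_-(x,y)e_-=\sum_{i=1}^{\ell}\chi(x-c_i)\,\varphi_i(y)\,X_i .
\end{equation}
The bumps occupy consecutive subintervals of $[\frac18,\frac38]$, and on each of
them the coefficient is a multiple of one fixed matrix. For fixed $y$, the
propagator in $x$ therefore satisfies
\begin{equation}\label{eq:prop}
J\,\Phi_y(\tfrac12,0)=M(y),\qquad
\|\Phi_y(x,x')\|\le\prod_{i:\,X_i\ne J}\bigl(1+\sup|\varphi_i|\bigr)\le K_2,
\end{equation}
for some $K_2\le2^{\poly}$ independent of $r$ and of the rotation angles. Finally,
define a function on $\T^2$ by
\begin{equation}\label{eq:w}
w(x,y)=f_-\Bigl(x,\;y-\frac{2x}Q\Bigr)
-f_+\Bigl(x-\frac12,\;y-\frac{2x-1}Q\Bigr),\qquad0\le x<1 .
\end{equation}
It vanishes near $x=0$ and $x=1$. The shear will compensate for the motion of $y$
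within a block.

\begin{lemma}\label{lem:trunc}
Let $\tau_0\ge2^{-\poly}$. For a suitable $r\le\poly$, one can compute in
polynomial time a real trigonometric polynomial $\tilde w$, of degree at most
$\poly$ and with coefficients in $\Q+i\Q$, such that
$\sup|\tilde w-w|\le\tau_0$.
\end{lemma}

\begin{proof}
The function $w$ is a signed sum of at most $2\ell$ terms
$\chi(x-c_j)\varphi_j(y-2x/Q)$, some translated by $\frac12$ in $x$. Up to sign,
the Fourier coefficient of such a term at $(k_1,k_2)$ is
\[
\hat\varphi_j(k_2)\,\hat\chi(\xi)\,e^{-2\pi i\xi c_j},\qquad\xi=k_1+2k_2/Q .
\]
Here $|\hat\varphi_j(k_2)|\le2^{\poly}|\hat\chi(k_2)|$, with a constant
independent of $r$. Put $N=r/\rho$. If $\max(|k_1|,|k_2|)>2N$, then $|k_2|>N$ or
$|\xi|>N$. By~\eqref{eq:spline}, the sum of $|\hat\chi|$ over any translate of
$\Z$ is $O(N)$, and the part outside $[-N,N]$ is $O(N\pi^{-r})$. Truncation at
degree $2N$ thus has uniform error at most $2^{\poly}N^2\pi^{-r}$. This is below
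$\tau_0/2$ for some $r\le\poly$. The remaining coefficients are explicit
elementary expressions. Round them to sufficient precision, preserving conjugate
symmetry.
\end{proof}

\subsection{Proof of $\PS$-completeness}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $M,Q,K_1$ from Proposition~\ref{prop:program} and $K_2$
from~\eqref{eq:prop}. Put $\tau_0=c'/(QK_1^2K_2^2)$, with a small absolute
rational constant $c'>0$. Lemma~\ref{lem:trunc} fixes $r$ and $\tilde w$. Let
$\Lambda\le2^{\poly}$ be an integer bounding the functions $f_\pm(\cdot,y)$ and
their Lipschitz constants. Choose an odd integer $T\ge\Lambda^2/\tau_0$ and set
\[
v=\frac{\tilde w}T,\qquad
\alpha=\Bigl(\frac12+\frac1{2T},\ \frac1{TQ}\Bigr),\qquad
\varepsilon=\frac{\tau_0}{2T}.
\]
The polynomial $\tilde w$ does not depend on $T$ and is bounded by $2^{\poly}$ on
the complex strip in (3). So we can also arrange (3) with $T\le2^{\poly}$. All
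these data are computed in polynomial time.

Fix any phase $\theta$ and any $|E|\le2\varepsilon$. The potential has period
$TQ$, and the first coordinate divides $\Z$ into blocks of length $T$. Let a
block start at $(x_0,y_0)$, and put $\eta=y_0-2x_0/Q$. At its site $j$ the second
coordinate is $y_j=y_0+j/(TQ)$, so $y_j-2x_j/Q=\eta$. By~\eqref{eq:w}, the value
of $w$ at that site is $f_-(x_j,\eta)$ for even $j$ and $-f_+(x_j,\eta)$ for odd
$j$. Lemma~\ref{lem:average} applies to the potential minus $E$, with
$\tau=2\tau_0$. By~\eqref{eq:prop}, the transfer matrix of the block is
\[
\pm M(\eta)+O(K_2^2\tau_0).
\]

From one block to the next, $x_0$ is unchanged and $\eta$ increases by $1/Q$.
Begin a period at the value of $\eta$ given by Proposition~\ref{prop:program}.
By Lemma~\ref{lem:product}, the transfer matrix over this period is, up to sign,
within $O(QK_1^2K_2^2\tau_0)\le1/8$ of the product in that proposition. The
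absolute value of its trace is thus within $3/4$ of $4(1-[\Psi])$. It is less
than $2$ if $\Psi$ is true and greater than $2$ if $\Psi$ is false. This proves
(1) and (2).

The instance $(v,\alpha,0,\varepsilon)$ shows that $\SPEC_2$ is $\PS$-hard. For
$d>2$, add variables on which $v$ does not depend. Proposition~\ref{prop:upper}
gives the matching upper bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For (a), choose $N$ and then $\varepsilon'$ so that both terms on the right
of~\eqref{eq:freq} are at most $\varepsilon/4$.

For (b), the Lyapunov exponent at $E=0$ vanishes for every phase if $\Psi$ is
true. Otherwise the trace over a period exceeds $3$ in absolute value, and the
exponent is at least $(\log2)/(TQ)$. The integrated density of states of a
periodic discrete Schr\"odinger operator has derivative at least $1/(2\pi)$
almost everywhere on its spectrum~\cite{DS}. Its increase over
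$[-2\varepsilon,2\varepsilon]$ is therefore at least $2\varepsilon/\pi$ if $\Psi$
is true, and zero otherwise. Both separations are at least $2^{-\poly}$.
\end{proof}

\section{Hardness of one-frequency butterflies}\label{sec:pixel}

Here the position of the frequency inside a pixel takes the place of $y$.

\begin{proof}[Proof of Theorem~\ref{thm:pixel}]
\emph{A word depending on a parameter.} Let $\mathcal C$ be a 3-CNF of length $n$
in $\nu$ variables, and let $P$ be the product of the first $\nu$ primes. Let
$\Gamma(k)$ be the value of $\mathcal C$ on the last $\nu$ binary digits of
$k\bmod P$. It is a residue formula by Lemma~\ref{lem:crt}, and every assignment
occurs because $P\ge2^\nu$. Apply Lemma~\ref{lem:read} with $m=10$ and put
$F(s)=\cos^{20}(\pi s)\widetilde\Gamma(s)$. If $\mathcal C$ is unsatisfiable,
then $0\le F\le2^{-10}$ on $\R$. Otherwise there is an integer $0\le k<P$ with
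$0.98\le F(s)\le1$ for $|s-k|\le1/100$.

Lemma~\ref{lem:formula} and~\eqref{eq:trace} give a word $M(s)$ of polynomial
length with
\begin{equation}\label{eq:trpixel}
|\tr M(s)-4(1-F(s))|\le\tfrac1{10}\qquad(s\in\R).
\end{equation}
The letters of $J^{-1}M(s)$ are constant elementary letters and rotations
$R(a+bs)$ with $b\in(\pi/P)\Z$.

\emph{The potential.} Let $Z\ge20P$ be a multiple of $2P$. Apply
Section~\ref{sub:potential} to the constant word $M(Z)$, without reducing its
angles modulo $2\pi$. The functions $f_\pm$, $w$ and $\tilde w$ now depend on $x$
alone. Let $|s|\le5P$ and $\lambda=1+s/Z$. Multiplying $f_\pm$ by $\lambda$
multiplies every parameter by $\lambda$, and
\[
\lambda(a+bZ)\equiv a+bs+as/Z\pmod{2\pi}.
\]
The propagator $\Phi_\lambda$ of $\lambda f_\pm$ therefore satisfies
\[
\|J\Phi_\lambda(\tfrac12,0)-M(s)\|\le2^{\poly}/Z,\qquad
\|\Phi_\lambda(x,x')\|\le2^{\poly},
\]
with polynomials independent of $Z$. For a large integer $T_0$ define
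\[
v=\frac{\tilde w}{T_0},\qquad
z=\Bigl(\frac12+\frac1{2T_0},\,0\Bigr),\qquad
\varepsilon=\frac P{T_0Z}.
\]

Let $(\alpha,E)$ be within $2\varepsilon$ of $z$. Write
$\alpha=\frac12+\frac1{2T}$ and $T=\lambda T_0$ with $\lambda=1+s/Z$. Then
\begin{equation}\label{eq:alpha}
\alpha-\Bigl(\frac12+\frac1{2T_0}\Bigr)=-\frac s{2T_0(Z+s)} ,
\end{equation}
so $|s|\le5P$ and $T|E|\le4P/Z$. Since $Tv=\lambda\tilde w$,
Lemma~\ref{lem:average} applies to $\lambda f_\pm$ with $\tau=2\tau_0+4P/Z$.
Choose $Z$, then $1/\tau_0$, then $T_0\ge200Z$ large enough, all at most
$2^{\poly}$. For every phase, the transfer matrix of every block is then within
$1/10$ of $\pm M(s)$.

\emph{The satisfiable case.} Odd integers $T$ correspond to values of $s$ spaced
by $2Z/T_0\le1/100$. Choose one with $|s-k|\le1/100$, and take $E=0$. The
operator is $T$-periodic, and by~\eqref{eq:trpixel} its trace over a period lies
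in $(-2,2)$. Thus $(\alpha,0)\in\mathfrak B(v)$. By~\eqref{eq:alpha}, this point
is within $\varepsilon$ of $z$.

\emph{The unsatisfiable case.} Now $\tr M(s)\ge3$ for all $s$. Fix $(\alpha,E)$
as above and a phase. For $\psi\in\ell^2(\Z)$, let $\xi_i$ be the vector
$(\psi_j,\psi_{j-1})^T$ at the $i$th start $j$. After changing the signs of the
$\xi_i$, we have
\[
\xi_{i+1}=B_i\xi_i+\zeta_i,\qquad B_i\in SL_2(\R),\qquad
\|B_i-M(s)\|\le\tfrac1{10}.
\]
The blocks have bounded length. Hence $\|\zeta\|\le C'\|(H-E)\psi\|$ and
$\|\psi\|\le C'(\|\xi\|+\|(H-E)\psi\|)$, with $\ell^2$ norms and with $C'$
independent of $\psi$. Moreover
\[
\xi_{i+1}+\xi_{i-1}=(B_i+B_{i-1}^{-1})\xi_i+\zeta_i-B_{i-1}^{-1}\zeta_{i-1},
\]
and $B_i+B_{i-1}^{-1}$ is within $1/5$ of $M(s)+M(s)^{-1}=(\tr M(s))I$. It
follows that $(3-\frac15-2)\|\xi\|\le(2+\|M(s)\|)\|\zeta\|$. The self-adjoint
operator $H-E$ is thus bounded below, so $E\notin\sigma(H)$. Therefore
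$\dist(z,\mathfrak B(v))\ge2\varepsilon$.
\end{proof}

\section{Discussion and limitations}\label{sec:disc}

\paragraph{Where the hardness lies.}
The potentials in Theorem~\ref{thm:main} are as regular and as weak as one could
ask. What makes them hard is the combination of weak coupling with two
exponentially separated time scales. In this regime the return map of an analytic
cocycle of low degree can depend on polynomially many digits of the remaining
phase.

\paragraph{Limitations.}
Both the potential and the frequency are part of the input, and our frequencies
are exponentially close to a resonance. We prove no lower bound for a fixed
Diophantine frequency, the setting of the small-coupling and large-coupling
theories~\cite{Eli,GSV}. We also prove none for a fixed potential, so
Theorem~\ref{thm:pixel} makes no claim about $\mathfrak B(2\cos2\pi x)$ itself.
That theorem uses the variation of the frequency across a pixel and gives no
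lower bound for $\SPEC_1$. Finally, all our results concern resolutions given in
binary. For fixed $d$, Lemma~\ref{lem:local} solves $\SPEC_d$ in time polynomial
in the input length, $\Lip(v)$ and $1/\varepsilon$.

\end{document}
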